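\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsfonts}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\FA}{FA}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\inn}{int}

\begin{document}

\title{Separating Homological Dehn Functions From the Word Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finite aspherical $2$-complex whose fundamental group has a cubic homological Dehn function and an unsolvable word problem. This answers a question of Brady, Kropholler, and Soroko. The same construction gives groups with solvable word problem and cubic homological Dehn function whose ordinary Dehn functions escape any given recursive bound.
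\end{abstract}

\maketitle

\section{Introduction}

The Dehn function $\delta_G$ of a finitely presented group $G$ counts the $2$-cells needed to fill loops by disks. The word problem of $G$ is solvable precisely when $\delta_G$ has a recursive upper bound; see \cite{bridson}. Filling $1$-cycles by $2$-chains instead gives the \emph{homological Dehn function} $\FA_G$. In some respects the two functions carry the same information. For instance, Gersten \cite{gersten} showed that $\FA_G$, like $\delta_G$, is linear only for hyperbolic groups. This paper asks how much $\FA_G$ knows about the word problem.

Bestvina--Brady groups \cite{bb} and their relatives have been the main tool for telling the two functions apart. Abrams, Brady, Dani, and Young \cite{abdy} found finitely presented groups with $\FA_G(n)\preceq n^5$ whose Dehn functions are at least exponential. These are subgroups of $\mathrm{CAT}(0)$ groups, so their word problems are solvable. Brady, Kropholler, and Soroko (\cite{bks}, Corollary 6.1) showed that some of Leary's generalized Bestvina--Brady groups \cite{leary} have a quartic homological Dehn function and an unsolvable word problem. Those groups are of type $\mathbf{FP}_2$ but are not finitely presented, and the finitely presented case was left open.

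\begin{question*}\textnormal{(\cite{bks}, Question 1.1)}
Must a finitely presented group have a solvable word problem if its homological Dehn function has a recursive upper bound?
\end{question*}

We show that the answer is no, even in dimension two and for a cubic bound.

\begin{thm}\label{main}
There is a finite aspherical $2$-complex whose fundamental group $G$ has an unsolvable word problem and satisfies $\FA_G(n)\simeq n^3$.
\end{thm}

The universal cover of this complex has no nonzero cycles above dimension one. So the homological filling functions of $G$ are polynomially bounded in every dimension, while $\delta_G$ has no recursive bound. Finite aspherical $2$-complexes with unsolvable word problem go back to Collins and Miller \cite{cm}; what is new here is the control on $\FA_G$.

\begin{example}\label{grope}
Let $w_1,w_2$ be non-commuting elements of the commutator subgroup of $F(\alpha,\beta)$. Take loops $\alpha_j,\beta_j$ for $j\geq0$, and attach $2$-cells that impose
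\[
\alpha_j=w_1(\alpha_{j+1},\beta_{j+1}),\qquad \beta_j=w_2(\alpha_{j+1},\beta_{j+1}).
\]
We call such a complex a \emph{grope}. If it continues forever, then $\alpha_0$ is not null-homotopic. If it stops at stage $N$ and we cap $\alpha_N,\beta_N$ with disks, then it is contractible, but every null-homotopy of $\alpha_0$ must reach the caps. As a $1$-cycle, however, $\alpha_0$ bounds a single $2$-cell.
\end{example}

Here is an outline of the proof of Theorem \ref{main}. We let the stages of a grope follow the steps of a computation, and we cap the grope when the computation halts. The triangles of the resulting infinite complex fall into finitely many one-parameter families. Each family is turned into a family of relators resembling the Dicks--Leary relators $e_1^m\cdots e_p^m$ \cite{dl}, and finitely many $2$-cells suffice to fill all of them. This step is modelled on the work of Brown and Leary \cite{bl}, who combine graphical small cancellation with embeddings of such families into groups of type $\mathbf F$. The cells that do the filling are of the kind used for $S$-machines \cite{sbr}.

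The area estimate builds on an idea of Chang (\cite{chang}, Section 4.2). To prove that the Bestvina--Brady group on the suspension of a path has at most cubic Dehn function, Chang cuts a diagram into stacks of non-crossing corridors. There are linearly many corridors, and their lengths grow at most quadratically along a stack. We also obtain $O(n)$ corridors of length $O(n^2)$. In our case the corridors are separated by regions whose area as disks has no recursive bound. Our main technical step, Lemma \ref{runs}, implies that these regions do not make the corridors grow faster, and that they can be filled cheaply by chains. The lower bound counts cells that cannot cancel, as in \cite{abddy} and \cite{chang}.

The gap between the two functions is also arbitrarily large when the word problem is solvable.

\begin{prop}\label{solvable}
For every recursive function $f$, there is a finite aspherical $2$-complex whose fundamental group $G$ has a solvable word problem and satisfies $\FA_G(n)\simeq n^3$ and $\delta_G\not\preceq f$.
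\end{prop}

Section \ref{sec prelim} collects background. Section \ref{sec gropes} describes the gropes, and Section \ref{sec complex} builds the finite complex from them. We compute its homological Dehn function and prove Theorem \ref{main} in Section \ref{sec cubic}. Proposition \ref{solvable} is proved in Section \ref{sec solvable}.

\section{Preliminaries}\label{sec prelim}

\subsection{Homological Dehn functions}

Let $X$ be a finite connected $2$-complex with fundamental group $G$ and universal cover $\widetilde X$. Chains are cellular and integral, and carry the $\ell^1$-norm. The \emph{homological area} of a $1$-cycle in $\widetilde X$ is the least norm of a $2$-chain that it bounds. The number $\FA_G(n)$ is the supremum of the homological areas of the $1$-cycles of norm at most $n$. We write $f\preceq g$ if $f(n)\leq Cg(Cn+C)+Cn+C$ for some $C$, and $f\simeq g$ if also $g\preceq f$. Up to $\simeq$, the function $\FA_G$ depends only on $G$; see \cite{bks}.

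Every $1$-cycle is a sum of edge loops whose lengths add up to its norm, so a cubic upper bound need only be checked on loops. In a contractible $2$-complex, each $1$-cycle bounds exactly one $2$-chain.

\subsection{Graphs of spaces and graphical small cancellation}

All our graphs of spaces have $\pi_1$-injective attaching maps. The vertex groups then inject, the universal cover is a tree of universal covers of the vertex and edge spaces, and the total space is aspherical if all the vertex and edge spaces are \cite{sw}.

Let $\Theta\to\Lambda$ be a combinatorial immersion of graphs, with $\Lambda$ finite and connected. The \emph{label} of a path in $\Theta$ is its image in $\Lambda$. A \emph{piece} is a reduced path in $\Lambda$ with two lifts to $\Theta$ that are not related by a label-preserving automorphism of $\Theta$. An \emph{arc} of a diagram is a path whose inner vertices have valence two.

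\begin{thm}\textnormal{(\cite{gruber}, Lemma 2.13)}\label{vk}
Suppose that no homotopically nontrivial closed path in $\Theta$ is labelled by a concatenation of fewer than six pieces. Attach a disk to $\Lambda$ along the label of each simple cycle of $\Theta$. Then every edge loop that is null-homotopic in the resulting complex has a van Kampen diagram in which every interior arc is a piece.
\end{thm}

In \cite{gruber} the graph $\Lambda$ has one vertex. Identifying the vertices of $\Lambda$ only adds a free factor to the fundamental group, so the version above follows.

\subsection{Collatz maps}

\begin{definition}
A \emph{Collatz map} is a partial map $T:\Z\to\Z$ given by finitely many \emph{rules}
\[
T(a_rm+b_r)=a'_rm+b'_r\qquad(m\in\Z,\quad r=0,\dots,R-1),
\]
together with an integer $h_0$ outside its domain. The coefficients are integers, $a_r,a'_r\geq1$, and the progressions $a_r\Z+b_r$ are pairwise disjoint. The \emph{halting set} is
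\[
S=\{h\in\Z \mid T^j(h)=h_0\text{ for some }j\geq0\}.
\]
Put $\mu=1.0005$. We call $T$ \emph{slow} if there is a constant $K\geq1$ such that
\begin{equation}\label{slow}
\mu^{-1}\leq\frac{K+|T(h)|}{K+|h|}\leq\mu\qquad\text{whenever $T(h)$ is defined.}
\end{equation}
\end{definition}

The encoding in the next proof is due to Minsky \cite{minsky} and Conway \cite{conway}.

\begin{lemma}\label{collatz}
For every recursively enumerable set $A\subseteq\mathbb N$, there are a slow Collatz map and an integer $q\geq 1$ such that $x\in A$ if and only if $q2^x\in S$.
\end{lemma}

\begin{proof}
Choose a register machine that, on input $x$, reaches its accepting state with empty registers exactly when $x\in A$. Assign distinct primes to its states and registers, with $2$ assigned to the input register. Code a configuration by the prime of its state times $\prod p_i^{x_i}$, where the register with prime $p_i$ holds $x_i$. Let $p$ be the product of all the primes used. If an integer is divisible by exactly one state prime, and that state is not a stopping state, then its residue modulo $p$ determines an instruction and the outcome of any zero test. Executing the instruction multiplies the integer by a positive rational number that depends only on this residue. This defines a Collatz map $T$, where $h_0$ is the prime of the accepting state. It has the required property, but need not be slow.

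Let $M$ be large and $L=RM$. For $0\leq j\leq M$ put
\[
x_{r,j}(m)=L\big((M-j)(a_rm+b_r)+j(a'_rm+b'_r)\big)+\epsilon_{r,j},
\]
where $\epsilon_{r,0}=\epsilon_{r,M}=0$ and $\epsilon_{r,j}=rM+j$ otherwise. Take the rules $x_{r,j}(m)\mapsto x_{r,j+1}(m)$ for $0\leq j<M$, and replace $h_0$ by $LMh_0$. The domains with $j=0$ are disjoint, and the others occupy distinct nonzero residues modulo $L$. The new map takes $LMh$ to $LM\,T(h)$ in $M$ steps, so $LMh$ is in the new halting set exactly when $h\in S$. As $M\to\infty$, the ratio of the two slopes in each new rule tends to $1$. Hence \eqref{slow} holds if we choose first $M$ and then $K$ large enough.
\end{proof}

\section{Gropes over Collatz maps}\label{sec gropes}

From now on we fix a slow Collatz map $T$. Constants may depend on $T$. For $j\geq 1$ let
\[
w_j=\prod_{i=100j+1}^{100j+100}\alpha^i\beta\alpha^{-i}\beta^{-1},
\]
and let $B$ be the presentation complex of
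\[
\big\langle\,\alpha,\beta,t_0,\dots,t_{R-1}\ \big|\ t_r^{-1}\alpha t_r=w_{2r+1},\ \ t_r^{-1}\beta t_r=w_{2r+2}\ \ (0\leq r<R)\,\big\rangle .
\]
A word $\beta^{\pm1}\alpha^{i}\beta^{\mp1}$ occurs at most once in the cyclic relators and their inverses, so the presentation is $C'(1/6)$. In particular, $\pi_1(B)$ has a linear Dehn function and a solvable word problem \cite{ls}. Since $w_{2r+1}$ and $w_{2r+2}$ do not commute, $B$ is a graph of spaces with one vertex space, the rose on $\alpha,\beta$, and one mapping cylinder for each rule.

Let $Y$ be the complex with a rose on loops $\alpha_h,\beta_h$ for every $h\in\Z$, and a copy of the $r$-th mapping cylinder from the rose $h$ to the rose $T(h)$ for every $h\in a_r\Z+b_r$. We write $t_h$ for the copy of $t_r$ in this cylinder. The cells of the rose $h$, and the remaining cells of the open cylinder leaving it, have \emph{height} $h$. Each rule is injective, so the natural map $Y\to B$ is an immersion. Let $Y^+$ be obtained from $Y$ by attaching two disks, the \emph{caps}, along $\alpha_{h_0}$ and $\beta_{h_0}$.

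\begin{lemma}\label{topology}
Every component of $Y^+$ is aspherical. A loop in $Y$ that meets a cell of height $h$ is null-homotopic in $Y^+$ if and only if $h\in S$ or its image in $B$ is null-homotopic. In particular, $\alpha_h$ is null-homotopic in $Y^+$ if and only if $h\in S$.
\end{lemma}

\begin{proof}
The cells with heights in $S$ form one component of $Y$. It is an increasing union of iterated mapping cylinders over the rose $h_0$, so the caps make it contractible. Any other component is a graph of aspherical spaces. Its universal cover maps to $\widetilde B$ by isomorphisms on vertex and edge spaces, and the induced map of trees is locally injective. Therefore this universal cover embeds in $\widetilde B$.
\end{proof}

Triangulate $B$ by its second barycentric subdivision, and pull the triangulation back to $Y$. We do not subdivide the caps. The edges of these triangulations will be called \emph{sides}. A side of $Y$ is determined by its image in $B$ and its height. If a triangle $\tau$ of $B$ lies in the $r$-th cylinder, then the triangles of $Y$ over it form a family $\tau_m$, $m\in\Z$. Over each side of $\tau$, the side of $\tau_m$ has height $a_rm+b_r$ for all $m$, or height $a'_rm+b'_r$ for all $m$. We call $a_r$, respectively $a'_r$, the \emph{slope} of $\tau$ on that side.

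Let $\widetilde Y$ be the disjoint union of the universal covers of the components of $Y^+$, and let $\Theta$ be its triangulated $1$-skeleton. Since $\Theta$ immerses in a simplicial graph, it has no loops or double sides.

\begin{lemma}\label{grope filling}
Let $\gamma$ be a closed path of $\ell$ sides in $\Theta$, all with heights in $[-H,H]$, where $H\geq1$. Then $\gamma$ bounds a $2$-chain in $\widetilde Y$ of norm $O(\ell)$ whose triangles have heights $O(H)$.
\end{lemma}

\begin{proof}
Push $\gamma$ into the unsubdivided $1$-skeleton, within the closed cells that contain its sides. This uses $O(\ell)$ triangles and gives a loop $\gamma'$ of length $O(\ell)$. All heights involved are $O(H)$.

Suppose that $\gamma'$ lies in the capped component, which is its own universal cover. Each $t_h$ separates the $1$-skeleton of this component, so the cycle $\gamma'$ is a combination of the loops $\alpha_h$ and $\beta_h$. The words $w_j$ have zero exponent sums. Thus each of these loops is the cellular boundary of a cap or of one unsubdivided $2$-cell of height $h$.

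Otherwise, regard $\gamma'$ as a loop in the contractible $2$-complex $\widetilde B$. Its unique filling there has norm $O(\ell)$. The vertex spaces that $\gamma'$ visits and the cylinders that it crosses form a contractible subcomplex of $\widetilde Y$, with heights $O(H)$. By uniqueness, the filling is supported in this subcomplex.
\end{proof}

A \emph{$\tau$-cycle} is the boundary of a triangle of $\widetilde Y$ that lies over $\tau$.

\begin{lemma}\label{preimage}
Each component of the preimage of $\partial\tau$ in $\Theta$ is a vertex, a side, or a $\tau$-cycle.
\end{lemma}

\begin{proof}
Two adjacent sides in the preimage lie over different sides of $\tau$. At most one side of $\tau$ is in the original $1$-skeleton of $B$. So one of the two runs through the interior of an original $2$-cell, and therefore belongs to a $\tau$-cycle. Since $\Theta\to B$ is an immersion, this cycle is a whole component.
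\end{proof}

\section{Finite aspherical complexes}\label{sec complex}

This section constructs a finite $2$-complex $X$, with edge loops $\sigma(\alpha_h)$ that are computable from $h$, and proves the following.

\begin{thm}\label{aspherical}
The complex $X$ is aspherical, and $\sigma(\alpha_h)$ is null-homotopic in $X$ if and only if $h\in S$.
\end{thm}

\subsection{The construction}

We first define a finite graph $\Lambda$. Orient each side of $B$, and subdivide it into edges $k_1,\dots,k_{1000}$, called \emph{struts}. For $j<1000$, attach a loop $e_j$, called a \emph{coil}, at the terminal vertex of $k_j$. Every side has its own struts and coils, although the notation does not show this. The number of struts traversed by a path $u$ is denoted by $\kappa(u)$.

Define $\sigma:Y^{(1)}\to\Lambda$ by sending a side of height $h$ to the path
\begin{equation}\label{label}
k_1e_1^h\,k_2e_2^h\cdots k_{999}e_{999}^h\,k_{1000}
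\end{equation}
along the corresponding side of $B$. After subdivision, $\sigma$ induces a combinatorial immersion $\Theta\to\Lambda$. Paths in $\Theta$ may now begin and end at subdivision points.

Let $W$ be obtained from $\Lambda$ by attaching all the triangles $\tau_m$ and the two caps along $\sigma$. For each triangle $\tau$ of $B$, let $D_\tau\subset\Lambda$ consist of the struts and coils on the three sides of $\tau$, and let $W_\tau=D_\tau\cup\bigcup_m\tau_m\subset W$. Define $\phi_\tau:D_\tau\to D_\tau$ as follows. It fixes all vertices, and on a side where $\tau$ has slope $s$ it is given by
\[
k_j\mapsto k_je_j^{s},\quad e_j\mapsto e_j\quad(j<1000),\qquad k_{1000}\mapsto k_{1000}.
\]
Replacing each $s$ by $-s$ gives a homotopy inverse $\phi_\tau^{-1}$. Up to free reduction,
\begin{equation}\label{shift}
\phi_\tau\big(\sigma(\partial\tau_m)\big)=\sigma(\partial\tau_{m+1}).
\end{equation}

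\begin{definition}
The complex $X$ is obtained from $\Lambda$ by attaching the two caps and, for every triangle $\tau$ of $B$, the cell $\tau_0$ and the product $D_\tau\times[0,1]$. The two ends of the product are attached by the inclusion and by $\phi_\tau$, respectively. The edges $\{v\}\times[0,1]$ are called \emph{rungs}. We put $G=\pi_1(X)$.
\end{definition}

\subsection{Taut paths}

Let $\widetilde\Lambda$ be the $1$-skeleton of the universal cover of $W$.

\begin{definition}
Suppose that $xy^{-1}$ labels a simple cycle of $\Theta$, and that
\[
\kappa(y)\leq2000,\qquad\kappa(x)\geq\kappa(y)+100.
\]
Then $x$ is called \emph{slack}, and replacing a subpath $x$ by $y$ is called a \emph{shortcut}. A path in $\Lambda$ or $\widetilde\Lambda$ is \emph{taut} if it is reduced and has no slack subpath. To \emph{tighten} a path is to apply free reductions and shortcuts until it is taut.
\end{definition}

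A shortcut is a homotopy in $W$, and it lowers the number of struts by
\begin{equation}\label{drop}
\kappa(x)-\kappa(y)\geq\tfrac1{41}\,\kappa(xy^{-1}).
\end{equation}
So tightening terminates.

\begin{lemma}\label{arcs}
Let $c$ be a simple cycle of $\Theta$, and let $x$ be a subpath of $c$ whose label lies in $D_\tau$.
\begin{enumerate}
\item We have $\kappa(c)\geq3000$, and every piece has at most two struts.
\item If $c$ is not a $\tau$-cycle, then either $\kappa(x)\leq1000$, or $\kappa(x)\leq2000$ and $\kappa(c)\geq4000$.
\item If the label of $x$ is taut, then $\kappa(x)<1550$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The cycle $c$ has at least three sides. The label of a reduced path in $\Theta$ with three struts contains some $(k_je_j^hk_{j+1})^{\pm1}$. This subpath determines a side of $B$ and a height, hence a side of $Y$. So any two lifts of the label differ by a deck transformation of a component of $\widetilde Y$.

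For (2) and (3), assume that $x$ is not contained in one side. By Lemma \ref{preimage}, it lies on a $\tau$-cycle. The cycle $c$ contains every side that $x$ enters. If $c$ is not this $\tau$-cycle, then $x$ enters only two sides, and $c$ has at least four sides because $\Theta$ has no double sides. Finally, if $\kappa(x)\geq1550$, then the $\tau$-cycle shows that $x$ is slack.
\end{proof}

By part (1), Theorem \ref{vk} applies to $\Theta\to\Lambda$. Since the components of $\widetilde Y$ are simply connected, the complex in that theorem has the same fundamental group as $W$. The curvature count in the next proof is the usual one that produces ladders; compare \cite{mw}.

\begin{lemma}\label{taut}\
\begin{enumerate}
\item Taut paths in $\widetilde\Lambda$ are embedded.
\item Let $u,v$ be taut paths in $\widetilde\Lambda$ with the same endpoints. If $u$ lies over $D_\tau$, then so does $v$, and $\kappa(u)\leq2\kappa(v)$.
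\item The map $\pi_1(W_\tau)\to\pi_1(W)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a diagram as in Theorem \ref{vk} that is a topological disk. Suppose that $\nu\in\{1,2\}$ boundary vertices, the \emph{corners}, cut its boundary into taut paths. Erase the other vertices of valence two, leaving $V$ vertices, $E$ arcs, and $F$ faces. Write $\inn(f)$ and $\ext(f)$ for the numbers of interior and boundary arcs of a face $f$, counted with multiplicity. From $2E\geq3V-\nu$ and $V-E+F=1$ we get
\begin{equation}\label{euler}
\sum_f\big(6-\inn(f)-2\ext(f)\big)=6F-2E\geq6-2\nu .
\end{equation}
If $\ext(f)=0$, then $\inn(f)\geq1500$. If $\ext(f)=1$, then $\inn(f)\geq5$, since otherwise the boundary arc of $f$ is slack. In both cases the term of $f$ is negative. Suppose that $\ext(f)\geq2$. Consecutive boundary arcs of $f$ are separated by interior arcs or by a corner of valence two. So the term of $f$ is at most $6-3\ext(f)+\nu(f)$, where $\nu(f)$ counts such corners on $f$. Hence the sum in \eqref{euler} is at most $\nu$.

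This rules out $\nu=1$. A taut path that is not embedded contains a simple closed subpath, and a diagram for that subpath is a disk with one corner. This proves (1).

When $\nu=2$, all the inequalities are equalities. Every face has two boundary arcs, and each gap between them is a corner or a single interior arc. Following the faces from one corner to the other, we see that every face has one arc on each of the two taut paths.

For (2), both paths are embedded, so a diagram for $uv^{-1}$ is a chain of disks with two corners, joined by paths common to $u$ and $v$. Consider a face, with cycle $c$ and boundary arcs $x\subseteq u$ and $y\subseteq v$. The complement of $y$ in $c$ has at most $\kappa(x)+4$ struts, and $\kappa(x)<1550$. If $c$ were not a $\tau$-cycle, Lemma \ref{arcs}(2) would give $\kappa(c)\geq2\kappa(x)+900$, and $y$ would be slack. So $c$ is a $\tau$-cycle. Then $y$ lies over $D_\tau$, and $\kappa(y)\geq3000-1554\geq\kappa(x)/2$. Summing over the faces proves (2).

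For (3), a slack path contains more than half of the struts of its cycle. By Lemma \ref{arcs}(2), every shortcut on a path in $D_\tau$ uses a $\tau$-cycle. Thus tightening a loop in $D_\tau$ is a homotopy in $W_\tau$. If the loop is null-homotopic in $W$, the result is a constant path by (1).
\end{proof}

\subsection{Asphericity}

The next argument adapts the two-generator embedding of Higman, Neumann, and Neumann \cite{hnn}.

\begin{lemma}\label{W}
The complexes $W$ and $W_\tau$ are aspherical, and every component of $Y^+$ is $\pi_1$-injective in $W$.
\end{lemma}

\begin{proof}
Up to homotopy, $W$ is the union of $Y^+$ and the mapping cylinder of $\sigma:Y^{(1)}\to\Lambda$. This cylinder has one square for each side of $Y$. For a side $i$ of $B$, let $N_i$ be the subgraph $e_2\cup k_3\cup e_3$ on $i$. Let $N$ be what remains after removing the open squares and the open edges of all the $N_i$. It is obtained from $Y^+$ by adding vertices and edges, so its components are aspherical, and the components of $Y^+$ are $\pi_1$-injective in it.

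The square of height $h$ over $i$ is a homotopy between the path $e_2^hk_3e_3^h$ in $N_i$ and a path
\[
k_2^{-1}e_1^{-h}\,p_h\,e_4^{-h}k_4^{-1}
\]
in $N$, where $p_h$ avoids $e_1$ and $e_4$. Pull $N_i$ away from $N$ by inserting an interval at each of their two common vertices. The squares over $i$ now form a product $\Omega_i\times[0,1]$, where the graph $\Omega_i$ has two vertices, joined by one edge for each height that occurs over $i$.

Consecutive edges of a nontrivial reduced loop in $\Omega_i$ have different heights. Map the loop to $N_i$ and kill every edge except $e_2,e_3$. We get an alternating product of powers of $e_2$ and $e_3$ whose inner exponents are differences of consecutive heights. This is nontrivial in $F(e_2,e_3)$. The same holds in $N$, using $e_1$ and $e_4$. So both attaching maps of $\Omega_i$ are $\pi_1$-injective, and $W$ is homotopy equivalent to a graph of aspherical spaces. The proof for $W_\tau$ is identical, with the disjoint union of the triangles $\tau_m$ in place of $Y^+$ and $D_\tau$ in place of $\Lambda$.
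\end{proof}

\begin{proof}[Proof of Theorem \ref{aspherical}]
By \eqref{shift}, $\phi_\tau$ extends to a map $W_\tau\to W_\tau$ that takes the cell $\tau_m$ to $\tau_{m+1}$ and induces an automorphism of $\pi_1(W_\tau)$. Let $X'$ be obtained from $W$ by attaching each $W_\tau\times[0,1]$ by the inclusion and $\phi_\tau$. By Lemmas \ref{taut}(3) and \ref{W}, this is a graph of aspherical spaces. So $X'$ is aspherical and $\pi_1(W)$ injects into $\pi_1(X')$.

The cells of $X'$ outside $X$ are the $2$-cells $\tau_m$ with $m\neq0$ and the $3$-cells $\tau_m\times[0,1]$. The boundary of such a $3$-cell passes once over each of $\tau_m$ and $\tau_{m+1}$, and otherwise lies in $X$. Working outward from $m=0$, we build $X'$ from $X$ by elementary expansions. Hence $X\to X'$ is a homotopy equivalence. The claim about $\sigma(\alpha_h)$ follows from Lemmas \ref{topology} and \ref{W}.
\end{proof}

\section{Complexes with cubic homological Dehn functions}\label{sec cubic}

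We now determine the homological Dehn function of $G$.

\begin{thm}\label{cubic}
For every slow Collatz map, $\FA_G(n)\simeq n^3$.
\end{thm}

The complexes $X$ and $X'$ have the same $1$-skeleton. So the $1$-skeleton of $\widetilde X$ consists of copies of $\widetilde\Lambda$, which we call \emph{sheets}, joined by rungs in the pattern of the Bass--Serre tree of $X'$. For a path $u$ over $D_\tau$, the \emph{corridor} $u\times[0,1]$ has $|u|$ cells and joins $u$ to $\phi_\tau(u)$ in an adjacent sheet.

\subsection{Lower bound}

We use loops of the kind that arise in the doubles studied in \cite{bbms}.

\begin{lemma}\label{lower}
We have $\FA_G(n)\succeq n^3$.
\end{lemma}

\begin{proof}
Choose triangles $\tau\neq\tau'$ that share a side in the interior of an original $2$-cell of $B$. They have the same slope $s$ there. On this side, consider the loops
\[
u_j=\big(e_1\,k_2e_2^{js}k_3\,e_3\,k_3^{-1}e_2^{-js}k_2^{-1}\big)^n .
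\]
Up to free reduction, $\phi_\tau(u_j)=\phi_{\tau'}(u_j)=u_{j+1}$. Let $\theta,\theta'$ be the rungs of $\tau,\tau'$ at the base point of $u_j$. The loop $\theta^{-n}u_0\theta^n\,\theta'^{-n}u_0^{-1}\theta'^{n}$ has length $16n$. It bounds two stacks of corridors that meet along $u_n$, each consisting of the corridors $u_j\times[0,1]$ for $0\leq j<n$.

These $2n$ corridors lie over distinct edges of the Bass--Serre tree, since the path $\theta^n\theta'^{-n}$ does not backtrack in the tree. Each $u_j$ is reduced and uses only two different struts of $\Lambda$, so it is taut. By Lemma \ref{taut}(1), its lifts are embedded. Hence no cells cancel, and the filling has norm $2\sum_{j<n}|u_j|\geq2n^3$. It is the only filling, because $\widetilde X$ is a contractible $2$-complex.
\end{proof}

\subsection{Upper bound}

Let $\gamma$ be an edge path in $\widetilde X$ with both endpoints in one sheet. If $\gamma$ contains a rung, then it backtracks in the Bass--Serre tree. So it has a subpath $\theta_1v\theta_2$, where $v$ lies in a sheet and the rungs $\theta_1,\theta_2$ cross the same edge space, of some type $\tau$, in opposite directions. The endpoints of $v$ are joined by a path over $D_\tau$. As in the proof of Lemma \ref{taut}(3), that path stays over $D_\tau$ when it is tightened. Now tighten $v$ to a taut path $u$. By Lemma \ref{taut}(2), $u$ lies over $D_\tau$. We can therefore \emph{push} $u$ across a corridor, replacing $\theta_1u\theta_2$ by $\phi_\tau^{\pm1}(u)$. The corridor has $O(|u|)$ cells.

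Repeat this until no rungs remain, and then tighten once more. We call the whole process \emph{flattening}, and the paths obtained after each free reduction, shortcut, or push are its \emph{stages}. No step increases $\kappa$. By Lemma \ref{taut}(1), flattening a loop ends with a constant path. A \emph{run} is a subpath that consists only of coil edges.

\begin{lemma}\label{runs}
In every stage of the flattening of a loop of length $n$, every run has length $O(n)$.
\end{lemma}

A single push may add coil edges next to every strut, and shortcuts may merge runs. So it is not enough to track the total length. We measure length with a weight that decays away from a chosen point, and we need two lemmas about this weight.

For vertices $p,q$ of $\widetilde X$, let $d(p,q)$ be the least number of struts in an edge path from $p$ to $q$. In this pseudometric, coils and rungs have length zero. For an edge $\varepsilon$, let $d(p,\varepsilon)$ be the distance to its nearer endpoint. Fix $0<\rho<1$ with $\rho^{-5000}\leq1.01$, and let $K$ be as in \eqref{slow}. For a vertex $z$, define
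\[
\omega_z(\varepsilon)=
\begin{cases}
\rho^{d(z,\varepsilon)}&\text{if $\varepsilon$ is a coil edge,}\\
K\rho^{d(z,\varepsilon)}&\text{if $\varepsilon$ is a strut,}\\
0&\text{if $\varepsilon$ is a rung.}
\end{cases}
\]
The weight of a path is the sum of the weights of its edges, counted with multiplicity.

\begin{lemma}\label{push}
A push increases $\omega_z$ by at most a constant that depends on neither $z$ nor the path.
\end{lemma}

\begin{proof}
Let $u$ be the taut path being pushed, and let $p,q$ be vertices on it. Flatten a path from $p$ to $q$ that has $d(p,q)$ struts. We obtain a taut path with at most $d(p,q)$ struts in the sheet of $u$. By Lemma \ref{taut}(2), the part of $u$ between $p$ and $q$ has at most $2d(p,q)$ struts. Apply this to the first and last vertices of $u$ within distance $j$ of $z$. It follows that at most $4j+2$ struts of $u$ are within distance $j$ of $z$.

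Every edge of $u$ has a counterpart in $\phi_\tau^{\pm1}(u)$. Corresponding endpoints are joined by rungs and coil edges, so the two edges have the same weight. In addition, each strut $\varepsilon$ gives rise to at most $s$ new coil edges, where $s$ is the largest slope, and each of them has weight at most $\rho^{d(z,\varepsilon)}$. The increase is therefore at most $s\sum_{j\geq0}(4j+2)\rho^j$.
\end{proof}

\begin{lemma}\label{shortcut}
A shortcut does not increase $\omega_z$. If it replaces a path whose runs have length at most $H$, where $H\geq1$, then all sides of its cycle have heights $O(H)$.
\end{lemma}

\begin{proof}
Let the shortcut replace $x$ by $y$, and let $x'$ be an initial subpath of $x$ with $\kappa(y)+100\leq2100$ struts. In $\Theta$, each of $x'$ and $y$ is a concatenation of at most four subpaths that lie in single sides. By \eqref{slow}, the values of $K+|h|$ on adjacent sides differ by a factor of at most $\mu^2$. Thus $K+|h|$ varies along $y^{-1}x'$ by a factor of at most $\mu^{14}\leq1.01$. Since $\kappa(y^{-1}x')\leq4100$, the same bound holds for $\rho^{d(z,\cdot)}$. Let $\omega_0$ be the product of the minima of these two quantities along $y^{-1}x'$.

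Consider a subpath of $y^{-1}x'$ that lies in one side of height $h$ and has $j$ struts. By \eqref{label}, it has between $(j-1)|h|$ and $(j+1)|h|$ coil edges. So its weight is between $(j-1)\omega_0$ and $1.03(j+1)\omega_0$. Using $\kappa(y)\leq2000$, we get
\[
\omega_z(y)\leq1.03\big(\kappa(y)+4\big)\omega_0\leq\big(\kappa(y)+96\big)\omega_0\leq\omega_z(x')\leq\omega_z(x).
\]

For the second claim, a side that lies entirely in $x$ has $|h|\leq H$. Every other side of the cycle is entered by $y^{-1}x'$. The path $x'$ contains two consecutive struts of some side, and that side also has $|h|\leq H$. The comparison of heights above then bounds the remaining sides.
\end{proof}

\begin{proof}[Proof of Lemma \ref{runs}]
For every $z$, the original loop has weight at most $Kn$. Free reductions and shortcuts do not increase the weight, and there are at most $n/2$ pushes. By Lemma \ref{push}, every stage has weight $O(n)$, uniformly in $z$. Given a run in some stage, take $z$ to be its first vertex. Then every edge of the run has weight $1$, so the run has length $O(n)$.
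\end{proof}

\begin{proof}[Proof of Theorem \ref{cubic}]
By Lemma \ref{lower}, only the upper bound remains. Flatten a loop $\gamma$ of length $n$ in $\widetilde X$. As a $1$-cycle, $\gamma$ is the sum of the boundaries of the corridors used by the pushes and the loops $xy^{-1}$ used by the shortcuts.

Each stage has at most $n$ struts and rungs, and hence at most $n+1$ maximal runs. By Lemma \ref{runs}, its length is $O(n^2)$. There are at most $n/2$ corridors, so together they have $O(n^3)$ cells.

Next, by \eqref{shift}, the loop $\sigma(\partial\tau_m)$ is filled in $X$ by the cell $\tau_0$ and a stack of $|m|$ annular corridors, each of length $O(|m|+1)$. So the boundary of a triangle of height $h$ has area $O(h^2+1)$ in $\widetilde X$. Consider a shortcut with cycle $c$. By Lemmas \ref{runs} and \ref{shortcut}, the sides of $c$ have heights $O(n)$. By Lemma \ref{grope filling}, $c$ bounds a chain of norm $O(\kappa(c))$ in $\widetilde Y$, made of caps and of triangles of heights $O(n)$. The component of $\widetilde Y$ containing $c$ is simply connected, so its map to $W$ has a lift to $\widetilde W$ that takes $c$ to the given loop $xy^{-1}$. Replace each triangle in the image chain by its stack. We obtain a filling of $xy^{-1}$ in $\widetilde X$ of norm $O(\kappa(c)\,n^2)$.

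Finally, $\gamma$ has at most $n$ struts, so \eqref{drop} shows that the sum of $\kappa(c)$ over all shortcuts is at most $41n$. Hence the shortcuts also contribute $O(n^3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{collatz} to a set $A$ that is recursively enumerable but not recursive. Then $S$ is not recursive. By Theorem \ref{aspherical}, the finite $2$-complex $X$ is aspherical and $G$ has an unsolvable word problem. Theorem \ref{cubic} gives $\FA_G(n)\simeq n^3$.
\end{proof}

\begin{remark}
We do not know whether a finitely presented group with a quadratic homological Dehn function can have an unsolvable word problem. Lemma \ref{lower} shows that our complexes never give such a group.
\end{remark}

\section{Complexes with solvable word problem}\label{sec solvable}

The halting set turns out to be the only obstacle to solving the word problem of $G$.

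\begin{lemma}\label{decide}
If $S$ is recursive, then $G$ has a solvable word problem.
\end{lemma}

\begin{proof}
A reduced path $x$ in $\Lambda$ with at least three struts has at most one lift to $Y^{(1)}$, and we can compute it. Since $Y$ is locally finite and explicitly given, we can list the finitely many reduced paths $y$ with the same endpoints and $\kappa(y)\leq2000$. By Lemma \ref{topology}, we can decide which loops of $Y$ lift to closed paths in $\Theta$, and hence whether $xy^{-1}$ lifts to a simple cycle. So tightening is effective. By Lemma \ref{taut}, a path in $\Lambda$ with endpoints in $D_\tau$ is homotopic in $W$ to a path in $D_\tau$, relative to its endpoints, exactly when it tightens to one. Likewise, a loop is null-homotopic in $W$ exactly when it tightens to a constant path. We can thus detect and perform all the pushes in a flattening, and Britton's Lemma \cite{ls} solves the word problem.
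\end{proof}

\begin{proof}[Proof of Proposition \ref{solvable}]
We may assume that $f$ is increasing and $f(n)\geq n$. By diagonalization, there is a recursive set $A\subseteq\mathbb N$ for which membership of $x$ cannot be decided in time $O\big(2^{f(3^x)^2}\big)$.

Take a register machine that decides $A$, and modify it to work in rounds while storing the input $x$ and a bound $b$. In each round it clears the other registers, increases $b$, and simulates $b$ steps of the original machine on $x$. If the simulation has ended, it empties all registers and stops with the same answer. Each loop within a round counts down a register. So from any configuration, the new machine either stops or begins a round, and in the second case it also stops eventually.

Apply the proof of Lemma \ref{collatz} to this machine. The first Collatz map in that proof preserves the sign of an integer, its number of state prime factors counted with multiplicity, and its factors prime to $p$. So its halting set consists of codes of configurations, and is recursive. Slowing the map keeps the halting set recursive. By Lemma \ref{decide} and Theorems \ref{aspherical} and \ref{cubic}, it remains to show that $\delta_G\not\preceq f$.

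If $\delta_G\preceq f$, then an exhaustive search decides whether a word of length $n$ is trivial in time $2^{O(f(Cn))}$, for some constant $C$. The loop $\sigma(\alpha_{q2^x})$ has length $O(2^x)$, and it is null-homotopic exactly when $x\in A$. So $A$ could be decided in time $2^{O(f(3^x))}$, contrary to its choice.
\end{proof}

\end{document}
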